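\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\bN{\mathbb N} \def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\cF{\mathcal F} \def\cH{\mathcal H} \def\cN{\mathcal N} \def\cT{\mathcal T}
\def\dens{\mathrm{dens}} \def\covol{\mathrm{covol}}

\title[Power-free integer parts]{On the probability that the integer parts of powers and polynomials are power-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\floor{n^c}$ is squarefree for a set of $n$ of natural density $6/\pi^2$ whenever $1<c<2$, and more generally that it is $k$-free with density $1/\zeta(k)$ for every non-integer $c\in(1,k)$. The same density is obtained for $\floor{f(n)}$ when $f$ is any real polynomial of degree less than $k$ with an irrational nonconstant coefficient.

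For squarefree values, the previous range was $c<149/87$, due to Cao and Zhai.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
For an integer $k\ge2$, the number $1/\zeta(k)$ answers two classical questions. It is the probability that $k$ random integers are coprime, and also the probability that one random integer is $k$-free, that is, not divisible by the $k$th power of a prime. Both answers are expected to persist when the random integers are replaced by integer parts of smooth functions.

The first question has been studied for $\gcd(n,\floor{f_1(n)},\dots,\floor{f_{k-1}(n)})$ by Bergelson and Richter \cite{BR} when the $f_i$ belong to a Hardy field, and by Banks and Shparlinski \cite{BS} and Champagne \cite{Ch} when they are polynomials. Holdridge \cite{Ho} recently proved the expected density for polynomials with no Diophantine condition on the coefficients. In these problems a common prime factor divides $n$, which restricts both its size and the values of $n$ to be considered. Holdridge points out that, without this help, it is not clear how to bound the number of $n\le N$ for which a given large prime divides $\floor{f(n)}$.

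The second question offers no such help. Writing $\dens$ and $\overline{\dens}$ for natural and upper density, it asks for which $f$ we have
\begin{equation}\label{main_eq}
\dens\{n\in\bN:\floor{f(n)}\text{ is $k$-free}\}=\frac1{\zeta(k)}.
\end{equation}
An integer $q\ge1$ divides $\floor{f(n)}$ exactly when $\{f(n)/q\}<1/q$. Inclusion-exclusion over the primes up to $R$ therefore gives the following criterion.

\begin{prop}\label{criterion}
Let $f:\bN\to\bR$ and suppose that:
\begin{enumerate}
\item $f(n)/q$ is equidistributed (mod $1$) for every $q\in\bN$, and
\item $\displaystyle\lim_{R\to\infty}\overline{\dens}\{n\in\bN: p^k\mid\floor{f(n)}\text{ for some prime }p>R\}=0$.
\end{enumerate}
Then \eqref{main_eq} holds.
\end{prop}

The difficulty lies in condition (2). The most studied case is the Piatetski-Shapiro sequence $\floor{n^c}$, where $c>1$ is not an integer. For $k=2$, Stux \cite{St} treated $c<4/3$ and Rieger \cite{Ri} treated $c<3/2$. Cao and Zhai reached $c<61/36$ in \cite{CZ1} and $c<149/87=1.7126\ldots$ in \cite{CZ2}; a detailed proof of the last result is given by Baker, Banks, Br\"udern, Shparlinski and Weingartner \cite[Theorem 4]{BBBSW}. For $k=3$, Zhang and Li \cite{ZL} obtained $c<11/6$ and Deshouillers \cite{De} obtained $c<2$. All of this work relies on exponential sums.

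We will prove \eqref{main_eq} for all non-integer $c\in(1,k)$, and for a wider class of functions. We say that a smooth function $f:[1,\infty)\to(0,\infty)$ has \emph{index} $c$ if, for every $j\ge1$,
\[\lim_{x\to\infty}\frac{x^jf^{(j)}(x)}{f(x)}=c(c-1)\cdots(c-j+1).\]
Examples are $\alpha x^c$ with $\alpha>0$, and $x^c\log 2x$. By l'H\^opital's rule, when $c\notin\bZ$ every smooth positive Hardy field function with $\log f(x)/\log x\to c$ has index $c$.

\begin{thm}\label{main_powers}
Let $k\ge2$, let $c\in(1,k)$ be a non-integer and let $f$ have index $c$. Then there is $\eta>0$ such that
\[\#\{n\le N:\floor{f(n)}\text{ is $k$-free}\}=\frac{N}{\zeta(k)}+O_{f,k}(N^{1-\eta}).\]
Moreover, the primes $p$ for which $\floor{p^c}$ is $k$-free have relative density $1/\zeta(k)$.

In particular, $\floor{n^c}$ is squarefree with density $6/\pi^2$ for every $1<c<2$.
\end{thm}

For polynomials we need only the irrationality hypothesis used in \cite{Ho}, so Liouville coefficients are allowed.

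\begin{thm}\label{main_poly}
Let $f(x)=\alpha_dx^d+\cdots+\alpha_0\in\bR[x]$, with $\alpha_i$ irrational for some $1\le i\le d$. Then \eqref{main_eq} holds for every $k>d$.
\end{thm}

Both results come from the following bounds, which hold for moduli of any size.

\begin{thm}\label{congruence}
Let $q\in\bN$, $a\in\bZ$ and $\eps>0$.
\begin{enumerate}
\item If $f\in\bR[x]$ has degree $d\ge1$ and leading coefficient $\alpha$, then for every interval $I$,
\[\#\{n\in I\cap\bZ:\floor{f(n)}\equiv a\ (\mathrm{mod}\ q)\}\ll_{d,\alpha,\eps}q^\eps\bigl(1+|I|q^{-1/d}\bigr).\]
\item If $c>1$ is not an integer and $f$ has index $c$, then
\[\#\{n\le N:\floor{f(n)}\equiv a\ (\mathrm{mod}\ q)\}\ll_{f,\eps}N^\eps\bigl(1+Nq^{-1/c}\bigr).\]
\end{enumerate}
\end{thm}

The exponent $1/d$ in (1) is best possible, as $f(x)=x^d$ with $q=p^d$ and $a=0$ shows. For integer polynomials, bounds of this strength are due to Konyagin and Steger \cite{KS} and Coppersmith \cite{Co}. For real polynomials, the method of divided differences gives exponents of order $1/d^2$; see Huxley and Sargos \cite{HS} and Letendre \cite{Le}.

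We expect \eqref{main_eq} to hold for every $k\ge2$, whatever the degree or the non-integer index. Our method stops where $\sum_pp^{-k/c}$ or $\sum_pp^{-k/d}$ ceases to converge. In particular, it does not show that $\floor{\alpha n^2}$ is squarefree with density $6/\pi^2$ for every irrational $\alpha$.

\section*{Notation}
We write $\floor{x}$ and $\{x\}$ for the integer and fractional parts of $x$, and $|I|$ for the length of an interval $I$. The letter $p$ denotes a prime, and $\mu$ is the M\"obius function.

The symbols $\ll$, $\gg$, $\asymp$ and $O$ have their usual meanings. A term $o(1)$ tends to $0$ as $N\to\infty$, uniformly in $q$ and $a$.

An irreducible polynomial always means a nonconstant irreducible element of $\bZ[x,y]$. Such a polynomial is primitive.

\section*{Outline of the proof}
A solution of $\floor{f(n)}=qm+a$ is an integer point $(n,m)$ in a tube of width about $1/q$ around the curve $y=(f(x)-a)/q$. Over an interval of length slightly less than $q^{1/c}$, Minkowski's theorem provides an integer polynomial $P$ of bounded degree with $|P|<1$ on the tube. All our points over that interval then lie on $P=0$. This step is a form of the determinant method of Bombieri and Pila \cite{BP}, as adapted to approximate equations by Heath-Brown \cite{HB} and Huxley \cite{Hu}, and of Coppersmith's lattice method \cite{Co}. Brisebarre and Hanrot \cite{BH} use such polynomials to compute the integer points near a curve.

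There are about $Nq^{-1/c}$ intervals, so we need each to contain $O(N^\eps)$ points on average. The obstacle is that the curve $P=0$ may be rich in integer points, and general bounds for curves are too weak to rule this out.

The main idea is to bound the number of zeros of $P$ in a tube in terms of the supremum of $|P|$ \emph{on that tube}. We do this in Section \ref{tube_section}, by comparing the covolume of a lattice of polynomials with its filtration by powers of $P$. The larger the supremum, the fewer zeros there are. This resembles the results of Ellenberg and Venkatesh \cite{EV} and Walsh \cite{Wa}, in which curves of large height have few points.

When $f$ is a polynomial, no nonzero integer polynomial is much smaller than $1$ on a tube of length $q^{1/d}$. Theorem \ref{congruence}(1) then follows quickly, in Section \ref{poly_section}.

When $f$ has non-integer index, $P$ can be very small. In Section \ref{decomposition_section} we therefore lengthen the interval until the supremum is about $1$. The single curve $P=0$ then accounts for all the points over many of the original intervals. In Section \ref{easy_section} we show that this compensates for its richness, unless $P=0$ is the graph of a polynomial. Those graphs are the major arcs of Huxley and Sargos \cite{HS}, and in Section \ref{hard_section} we count them through their leading coefficients.

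\section{Integer zeros in a tube}\label{tube_section}
In this section $N\ge2$ is a real parameter, $r\in\bN$ is fixed, and $\beta$ lies in a fixed compact subset of $(0,\infty)$. Implied constants may depend on $r$, on this set, on $\eps$ and on the constants in the hypotheses. They do not otherwise depend on $N$, $\beta$ or the tube.

Give $x^iy^j$ the weight $i+\beta j$. The weight of a nonzero polynomial is the largest weight of its monomials, and is additive under multiplication. Let $V_K$ be the space of real polynomials of weight at most $K$, let $\Lambda_K=V_K\cap\bZ[x,y]$ and let $n_K=\dim V_K$. Comparison with integrals gives
\begin{equation}\label{counts}
n_K=\frac{K^2}{2\beta}+O(K+1),\qquad \sum_{i+\beta j\le K}i,\ \sum_{i+\beta j\le K}\beta j=\frac{K^3}{6\beta}+O(K^2+1).
\end{equation}

Given $g\in\bR[x]$ of degree at most $r$, an interval $I=[x_0,x_0+L]$ and $\delta>0$, put
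\[\Phi(u,w)=\bigl(x_0+Lu,\ g(x_0+Lu)+\delta w\bigr),\qquad \cT=\Phi([0,1]\times[-1,1]).\]
We call $\cT$ the \emph{tube} of width $\delta$ around $g$ over $I$, and write $\|P\|=\sup_{\cT}|P|$. We also give $V_K$ the Euclidean norm $|P|_2$ of the coefficient vector of $P\circ\Phi$. If $P$ and $Q$ have bounded weight, then $P\circ\Phi$ and $Q\circ\Phi$ have bounded degree, so by compactness
\begin{equation}\label{norms}
\|P\|\asymp|P|_2,\qquad\|PQ\|\asymp\|P\|\,\|Q\|,\qquad\sup_{\Phi([-C,C]^2)}|P|\ll_C\|P\|.
\end{equation}
Note that if $P\in\bZ[x,y]$ and $\|P\|<1$, then $P$ vanishes at every integer point of $\cT$.

Let $\Delta_K$ be the covolume of $\Lambda_K$ with respect to $|\cdot|_2$. For $\sigma=O(1)$, we say that $\cT$ has \emph{exponent} $\sigma$ if
\begin{equation}\label{exponent}
\Delta_K\ll_KN^{\sigma K^3/(3\beta)+O(K^2)}\qquad(K\ge1),
\end{equation}
where the constant in $O(K^2)$ is independent of $K$.

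\begin{lemma}\label{auxiliary}
Suppose that $\cT$ has exponent $\sigma\le-\eps$ and that $N$ is large. Then there is an irreducible $P$ of weight $O(1)$ with $\|P\|<1$.
\begin{proof}
By Minkowski's theorem and \eqref{counts}, there is a nonzero $Q\in\Lambda_K$ with
\[\|Q\|\ll_K\Delta_K^{1/n_K}\ll_KN^{2\sigma K/3+O(1)}.\]
For a large fixed $K$ this is $O(N^{-1})$. By \eqref{norms}, one of the irreducible factors of $Q$ has norm less than $1$.
\end{proof}
\end{lemma}

We will use the Yomdin--Gromov parametrisation of plane curves \cite{Gr}; see also \cite{PW}.

\begin{lemma}\label{gromov}
For $E,b\in\bN$ there is $C=C(E,b)$ with the following property. The zero set in $[0,1]\times[-1,1]$ of any nonzero real polynomial of degree at most $E$ is covered by the images of at most $C$ maps $\psi:(0,1)\to\bR^2$ of class $C^b$, whose derivatives of orders $0,\dots,b$ are bounded by $C$.
\end{lemma}

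The next lemma is our main tool.

\begin{lemma}\label{key}
Suppose that $\cT$ has exponent $\sigma$. Let $P$ be irreducible of weight $W=O(1)$, with $\|P\|\gg N^h$ and $h=O(1)$. Then the number $\cN$ of integer zeros of $P$ in $\cT$ satisfies
\[\cN\ll N^\eps(1+N^\tau),\qquad\text{where}\quad\tau=\frac{2\beta\sigma}{W}-\frac{\beta h}{W^2}.\]
\begin{proof}
Fix a large integer $J$. Let $B$ be $\deg P$ times the largest degree of an element of $V_{JW}$. Apply Lemma \ref{gromov} to $P\circ\Phi$ with $b=n_{JW}$, and put $T=\floor{\cN/(C(B+1))}$. If $T=0$ we are done. Otherwise, split $(0,1)$ into $T$ equal parts. For one of the maps $\psi$ and one of these parts $U$, the arc $\Phi(\psi(U))$ contains a set $S$ of more than $B$ integer zeros of $P$.

Let $1\le j\le J$, and put $V'=PV_{(j-1)W}$ and $D_j=n_{jW}-n_{(j-1)W}$. The subspace of $V_{jW}$ vanishing on $S$ is defined over $\bQ$, so by B\'ezout's theorem it equals $V'$. Hence there are $z_1,\dots,z_{D_j}\in S$ such that evaluation at these points is an isomorphism from the orthogonal complement of $V'$ in $V_{jW}$ onto $\bR^{D_j}$. Let $\pi$ be the orthogonal projection onto this complement. Gauss's lemma gives $\Lambda_{jW}\cap V'=P\Lambda_{(j-1)W}$, and so
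\[\Delta_{jW}=\covol(P\Lambda_{(j-1)W})\,\covol(\pi\Lambda_{jW}).\]
By \eqref{norms}, multiplication by $P$ multiplies all lengths by $\gg_J\|P\|$. The first factor is therefore $\gg_J\|P\|^{n_{(j-1)W}}\Delta_{(j-1)W}$.

For the second factor, take an orthonormal basis $e_1,\dots,e_{D_j}$ of the complement. Evaluation kills $V'$, so it maps $\pi\Lambda_{jW}$ injectively into $\bZ^{D_j}$. Thus
\[\covol(\pi\Lambda_{jW})\,|\det(e_i(z_l))|\ge1.\]
Write $z_l=\Phi(\psi(t_l))$ with $t_l\in U$. The functions $F_i=e_i\circ\Phi\circ\psi$ have derivatives $O_J(1)$ up to order $b$. Passing to divided differences, as in \cite{BP}, we get
\[|\det(F_i(t_l))|=\prod_{l<l'}|t_l-t_{l'}|\cdot|\det(F_i[t_1,\dots,t_l])|\ll_JT^{-D_j(D_j-1)/2}.\]
Combining these estimates for $j=1,\dots,J$, and using $\Delta_0=1$, gives
\begin{equation}\label{telescope}
T^{\sum_{j=1}^JD_j(D_j-1)/2}\ \|P\|^{\sum_{j=0}^{J-1}n_{jW}}\ll_J\Delta_{JW}.
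\end{equation}

By \eqref{counts}, we have $\sum_{j\le J}D_j=O(J^2)$ and
\[\sum_{j=0}^{J-1}n_{jW}=\frac{W^2J^3}{6\beta}+O(J^2),\qquad\sum_{j=1}^JjD_j=Jn_{JW}-\sum_{j=0}^{J-1}n_{jW}=\frac{W^2J^3}{3\beta}+O(J^2).\]
By the Cauchy--Schwarz inequality, the exponent of $T$ in \eqref{telescope} is at least $W^4J^3/(6\beta^2)-O(J^2)$. Since $W\ge\min(1,\beta)$, it follows from \eqref{exponent} that $T\ll_JN^{\tau+O(1/J)}$. We conclude by taking $J$ large in terms of $\eps$.
\end{proof}
\end{lemma}

\section{The polynomial case}\label{poly_section}
\begin{proof}[Proof of Theorem \ref{congruence}(1)]
We may assume that $q$ is large and $\eps<1$. Put $N=q^{1/d}$, $\beta=d$, $g=(f-a)/q$ and $\delta=1/q$. If $\floor{f(n)}=qm+a$, then $|m-g(n)|\le\delta$.

Consider the tube over an interval of length $L=N^{1-\theta}$, where $0\le\theta\le1$. Composition with $\Phi$ preserves the space of polynomials of weight at most $K$. It is triangular when monomials are ordered first by $j$ and then by $i$, with diagonal entries $L^i\delta^j$. Hence $\Delta_K=\prod_{i+dj\le K}L^i\delta^j$, and by \eqref{counts} the tube has exponent $-\theta/2$.

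We claim that when $L=N$, every nonzero $P\in\bZ[x,y]$ of bounded weight $W$ has $\|P\|\gg1$. Write the part of $P$ of weight $W$ as $\sum_{j=j_0}^{j_1}c_jx^{W-dj}y^j$, with $c_{j_0}\ne0$ and $dj_1\le W$. Put $v=\alpha u^d+w/q$. Giving $u$ and $w$ the weights $1$ and $d$, the part of $P\circ\Phi$ of weight $W$ is
\[(Nu)^{W-dj_1}v^{j_0}R(u,w),\qquad\text{where}\quad R=\sum_{j=j_0}^{j_1}c_j(qu^d)^{j_1-j}v^{j-j_0}.\]
The degree of $R$ in $w$ is at most $j_1-j_0$, and $R(1,-\alpha q)=c_{j_0}q^{j_1-j_0}$. So $R$ has a coefficient of size $\gg1$. The same is true of $v$, and the claim follows from the multiplicativity of norms.

Now take any interval of length $N^{1-\eps}$. By Lemma \ref{auxiliary}, the integer points of the tube over it are zeros of one irreducible $P$ of bounded weight. Enlarge the interval to length $N$ and apply Lemma \ref{key} with $\sigma=h=0$. This shows that there are $O(N^\eps)$ such points. Covering $I$ by these intervals gives the bound $O(N^\eps+|I|N^{2\eps-1})$, which suffices.
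\end{proof}

\section{A decomposition into maximal intervals}\label{decomposition_section}
In Sections \ref{decomposition_section}--\ref{hard_section}, $f$ has non-integer index $c>1$, the number $\eps\in(0,1/2)$ is fixed, $N$ is large and $0\le a<q$. Implied constants may depend on $f$ and $\eps$. By a \emph{solution} we mean a pair of integers $(n,m)$ with $N\le n\le2N$ and $\floor{f(n)}=qm+a$.

The definition of index implies that $f(N)=N^{c+o(1)}$, and that $f(Nt)/f(N)$ converges to $t^c$ with all derivatives, uniformly for $1/2\le t\le3$. In particular $f'>1$ on $[N,2N]$, so each of $n$ and $m$ determines the solution. Put
\[Z=f(N)=N^\gamma,\qquad Y=Z/q=N^\beta,\qquad\lambda_0=\beta/\gamma.\]
If $\beta<\eps$, there are only $O(N^\eps)$ values of $m$. We assume from now on that $\eps\le\beta\le\gamma$, and aim to show that
\begin{equation}\label{goal}
\text{the number of solutions is }O(N^{\lambda_0+5\eps}).
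\end{equation}
Since $\gamma=c+o(1)$ and $q\le Z$, we have $N^{\lambda_0}=Nq^{-1/\gamma}=N^{1+o(1)}q^{-1/c}$.

We first replace $f$ by a polynomial. Fix an integer $D\ge6$ with $n_{2c}\le D$ for all $\beta\ge\eps$, and put $\kappa=\eps/(4D)$ and $r=D+\ceil{(c+1)/\kappa}$. Divide $[N,2N]$ into equal intervals, between $N^\kappa$ and $N^{2\kappa}$ in number, and let $I_0$ be one of them. Let $\phi$ be the Taylor polynomial of degree $r$ of $f(Nt)/Z$ at the left endpoint of $I_0/N$. Then
\begin{equation}\label{close}
\phi^{(j)}(t)=\frac{d^j}{dt^j}t^c+o(1)\qquad(0\le j\le r)
\end{equation}
whenever $Nt$ is within $O(|I_0|)$ of $I_0$. The Taylor remainder on $I_0/N$ is $O(N^{-c-1})$. Hence every solution with $n\in I_0$ satisfies $|m-g(n)|\le\delta$, where
\[g(x)=Y\phi(x/N)-a/q,\qquad\delta=2/q.\]
For an interval $I\subseteq I_0$, let $\cT_I$ be the tube of width $\delta$ around $g$ over $I$, and let $\|\cdot\|_I$ be its norm. Define $\lambda=\lambda(I)$ by $|I|=N^{1-\lambda}$, so that $\lambda\ge\kappa$.

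\begin{lemma}\label{tube_exponent}
If $\lambda\le2$, then $\cT_I$ has exponent $1-\sqrt{\lambda/\lambda_0}$.
\begin{proof}
If $Nt_0$ is the left endpoint of $I$, then
\[\Phi(u,w)=\Bigl(N(t_0+N^{-\lambda}u),\ Y\bigl(\phi(t_0+N^{-\lambda}u)-a/Z+2N^{-\gamma}w\bigr)\Bigr).\]
So the coefficient of $u^sw^l$ in $x^iy^j\circ\Phi$ is $O_K(N^{i+\beta j-\lambda s-\gamma l})$ when $i+\beta j\le K$. By the Cauchy--Binet formula and \eqref{counts},
\[\Delta_K\ll_KN^{K^3/(3\beta)+O(K^2)-\Sigma},\]
where $\Sigma$ is the sum of the $n_K$ smallest values of $\lambda s+\gamma l$ over pairs of integers $s,l\ge0$. There are $K'^2/(2\lambda\gamma)+O(K'+1)$ pairs with $\lambda s+\gamma l\le K'$. The values in $\Sigma$ therefore run up to $K'=K\sqrt{\lambda\gamma/\beta}+O(1)$, and
\[\Sigma=\frac{K'^3}{3\lambda\gamma}+O(K^2)=\sqrt{\frac{\lambda}{\lambda_0}}\,\frac{K^3}{3\beta}+O(K^2).\qedhere\]
\end{proof}
\end{lemma}

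Next we show that polynomials of small weight cannot be too small on a tube. This is where we use that $c$ is not an integer. We call $P$ \emph{parabolic} if it has total degree $2$ and its quadratic part has discriminant $0$.

\begin{lemma}\label{zero_estimate}
Let $P\in\bZ[x,y]$ be nonzero of weight $W<2c$. Put $\nu=4$ if $P$ is parabolic and $\nu=n_W-1$ otherwise. Then $\|P\|_I\gg N^{W-\lambda\nu}$, and every coefficient of $P$ is $O(N^{\lambda\nu}\|P\|_I)$.
\begin{proof}
Let $\cH$ be the largest absolute value of a coefficient of $P^*(t,z)=P(Nt,Yz-a/q)$. A monomial of weight $W$ shows that $\cH\ge N^W$, and the coefficients of $P$ are $O(\cH)$. The coefficient of $u^l$ in $P\circ\Phi(u,0)$ is $N^{-\lambda l}/l!$ times the $l$th derivative of $P^*(t,\phi(t))$ at $t_0$. It is therefore enough to prove that one of the derivatives of order $0\le l\le\nu$ is $\gg\cH$.

Only finitely many sets of monomials occur as $\beta$ varies, and the condition on the discriminant is closed and passes to $P^*$. By \eqref{close} and compactness, it suffices to show that $P^*(t,t^c)$ cannot vanish to order $\nu+1$ at a point $t_0\in[1,2]$. Here $P^*$ is any nonzero real polynomial, either of weight at most $W$ or, in the parabolic case, of degree at most $2$ with discriminant $0$.

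The exponents $i+cj$ with $0\le i<2c$ and $j\ge0$ are distinct. Indeed, $i-i'=c(j'-j)$ is impossible for $|j'-j|=1$ because $c\notin\bZ$, and for $|j'-j|\ge2$ because $|i-i'|<2c$. Write $P^*(t,t^c)=\sum_\theta c_\theta t^\theta$. Vanishing to order $\nu+1$ means that
\[\sum_\theta c_\theta t_0^\theta\,\theta^l=0\qquad(0\le l\le\nu).\]
When $\nu=n_W-1$, this is a nonsingular Vandermonde system.

In the parabolic case the exponents are $0,1,2,c,c+1,2c$, and the system forces $c_\theta t_0^\theta$ to be proportional to $1/\Pi_\theta$, where $\Pi_\theta=\prod_{\theta'\ne\theta}(\theta-\theta')$. We compute
\[(\Pi_2,\Pi_{c+1},\Pi_{2c})=(c-1)^2\bigl(4(2-c),\ -c(c+1),\ 4c^2(2c-1)\bigr).\]
The condition $c_{c+1}^2=4c_2c_{2c}$ becomes $(c+1)^2=4(2-c)(2c-1)$. This says that $9(c-1)^2=0$, which is false.
\end{proof}
\end{lemma}

A \emph{dyadic} interval is one obtained from $I_0$ by repeated bisection. Call it \emph{good} if $\|P\|_I<1$ for some irreducible $P$ of weight at most $K_0$. By Lemmas \ref{auxiliary} and \ref{tube_exponent}, we can fix $K_0=O(1)$ so that every dyadic interval with $\lambda_0+\eps\le\lambda\le\lambda_0+2\eps$ is good.

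Let $\cF$ be the family of maximal good intervals. They cover $I_0$, have disjoint interiors and satisfy $\lambda\le\lambda_0+2\eps$. Thus
\begin{equation}\label{packing}
\#\cF\le N^{\lambda_0+2\eps},\qquad\sum_{I\in\cF}N^{-\lambda(I)}\le1.
\end{equation}
For each $I\in\cF$, choose a polynomial $P=P_I$ witnessing that $I$ is good, and let $\cN_I$ be the number of solutions with $n\in I$. All of these solutions are zeros of $P$. If $I\ne I_0$, then $P$ has norm at least $1$ over the parent of $I$, so \eqref{norms} gives
\begin{equation}\label{norm_one}
\|P_I\|_I\asymp1\qquad(I\in\cF,\ I\ne I_0).
\end{equation}

\section{The analysis of maximal intervals: the easier cases}\label{easy_section}
Let $I\in\cF$ and let $W$ be the weight of $P=P_I$. We call $I$ \emph{graphical} if $I\ne I_0$, $\lambda<\lambda_0$, $W<2c$, and $\pm P$ is $by-A(x)$ or $bx-A(y)$, with $b\in\bN$ and $A$ nonconstant.

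\begin{lemma}\label{easy}
If $I\in\cF$ is not graphical, then $\cN_I\ll N^{2\eps}(1+N^{\lambda_0-\lambda})$.
\begin{proof}
Suppose first that $I=I_0$, so that $\lambda\le2\kappa\le\eps$. If $W<2c$, then Lemma \ref{zero_estimate} gives $\|P\|_I\gg N^{\eps-2\kappa D}=N^{\eps/2}$, which is impossible. So $W\ge2c\ge\gamma$. All solutions lie in a box $[N,2N]\times[-CY,CY]$, which is a tube around the zero polynomial. On this tube $\Delta_K=\prod_{i+\beta j\le K}N^i(CY)^j$, so it has exponent $1$, and $\|P\|\gg N^W$. Lemma \ref{key} gives $\cN_I\ll N^{\eps+\beta/W}\le N^{\eps+\lambda_0}$, as required.

Now let $I\ne I_0$. By \eqref{norm_one} and Lemmas \ref{key} and \ref{tube_exponent},
\[\cN_I\ll N^\eps\bigl(1+N^{2\beta\sigma/W}\bigr),\qquad\sigma=1-\sqrt{\lambda/\lambda_0}.\]
This suffices if $\lambda\ge\lambda_0$, so assume that $\lambda<\lambda_0$. Then $0<\sigma\le1$ and
\[\lambda_0-\lambda=\sigma\bigl(\lambda_0+\sqrt{\lambda\lambda_0}\bigr)\ge\sigma(\lambda_0+\lambda).\]
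We are therefore done whenever
\begin{equation}\label{enough}
2\beta/W\le\lambda_0+\lambda+o(1).
\end{equation}
If $W\ge2c$, then $2\beta/W\le\lambda_0+o(1)$ and \eqref{enough} holds. So assume that $W<2c$. Lemma \ref{zero_estimate} shows that $W\le\lambda\nu+o(1)$ and that the coefficients of $P$ are $N^{O(1)}$. There are three cases.

\emph{Case 1: $P$ has degree at least $2$ in each variable, and is either parabolic or of total degree at least $3$.} We claim that $\nu\le W^2/\beta$. This gives $\beta/W\le\lambda+o(1)$, and hence \eqref{enough}.

We have $W\ge2$ and $W\ge2\beta$, which proves the claim when $\nu=4$. Otherwise, consider the convex hull of the integer points $(i,j)$ with $i,j\ge0$ and $i+\beta j\le W$. It has $n_W$ integer points and area at most $W^2/(2\beta)$. It contains $(0,0)$, $(2,0)$, $(0,2)$ and a point with $i+j\ge3$, so $(1,1)$ is an interior point. By Pick's theorem, $n_W-1$ is at most twice the area.

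\emph{Case 2: $P$ has total degree $2$ and degree $2$ in each variable, and is not parabolic.} Completing squares maps the solutions injectively to integer solutions of an equation $U^2-\mathfrak dV^2=M$, where $\mathfrak d\ne0$ and all quantities are $N^{O(1)}$. If $M=0$, then irreducibility shows that $\mathfrak d$ is not a square, so $U=V=0$. If $M\ne0$, the number of solutions with $|U|,|V|\le H$ is $O_\eta(|\mathfrak dMH|^\eta)$ for every $\eta>0$ \cite[Lemma 3.5]{VW}. Hence $\cN_I\ll N^\eps$.

\emph{Case 3: $P$ has degree at most $1$ in some variable.} If $P$ involves only one variable, then $\cN_I\ll1$. Otherwise, suppose that $P=B(x)y-A(x)$. As $I$ is not graphical, $B$ is nonconstant, and $A$ and $B$ are coprime by irreducibility. Taking the resultant gives an identity $UA+VB=R$ with $U,V\in\bZ[x]$ and a nonzero integer $R$ of size $N^{O(1)}$. For each solution we have $B(n)\mid A(n)$, and so $B(n)\mid R$. The divisor bound gives $\cN_I\ll N^\eps$. The case $P=B(y)x-A(y)$ is the same.
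\end{proof}
\end{lemma}

\section{The analysis of maximal intervals: polynomial graphs}\label{hard_section}
A single graphical interval may contain more than its share of solutions, so we bound their total contribution. The first lemma is standard (compare \cite{KS}).

\begin{lemma}\label{roots}
Let $A\in\bZ[x]$ have degree $e\ge1$ and content coprime to $b\in\bN$. Then an interval of length $\ell$ contains $O_{e,\eps}(b^\eps(1+\ell b^{-1/e}))$ integers $x$ with $b\mid A(x)$.
\begin{proof}
Let $p^s$ exactly divide $b$, with $s\ge1$. By Gauss's lemma, $|A(x)|_p=\prod|x-\theta|_p$ for $x\in\bZ$, where the product is over the roots $\theta\in\overline{\bQ}_p$ with $|\theta|_p\le1$. If $p^s\mid A(x)$, then some factor is at most $p^{-s/e}$. So $x$ lies in one of at most $e$ classes modulo $p^{\ceil{s/e}}$. Altogether, $x$ lies in one of $O(b^\eps)$ classes to a modulus which is at least $b^{1/e}$.
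\end{proof}
\end{lemma}

We state the next lemma in a form that allows the coordinates to be exchanged. Its notation is independent of Section \ref{decomposition_section}.

\begin{lemma}\label{graphs}
Let $e\in\bN$, $X,Y\ge2$ and $Z\ge\max(X,Y)$, and put $Q=Z/Y$. Let $G$ be smooth on an interval $U$ of length $O(X)$, with $|G^{(j)}|\asymp YX^{-j}$ for $j=e,e+1$. Let $\mathcal G$ be a finite family of closed subintervals of $U$ with disjoint interiors. Suppose that each $I\in\mathcal G$ comes with a primitive polynomial $by-A(x)$, where $b\in\bN$ and $\deg A=e$, such that
\begin{equation}\label{graph_norm}
b/Q+\sup_I|bG-A|\asymp1.
\end{equation}
Fix $C>0$, and let $M_I$ count the integer points $(x,y)$ with $x\in I$, $by=A(x)$ and $|y-G(x)|\le C/Q$. Then
\[\sum_{I\in\mathcal G}M_I\ll Z^\eps\Bigl(\#\mathcal G+\exp\Bigl(\frac{\log X\log Y}{\log Z}\Bigr)\Bigr).\]
\begin{proof}
Put $\xi=\log X/\log Z$, so that the exponential equals $XQ^{-\xi}$. For $I\in\mathcal G$, write $H=|I|$, $E=bG-A$ and $H_b=X(bY)^{-1/(e+1)}$. Then $b\ll Q$, and $|E^{(e+1)}|\asymp H_b^{-e-1}$ on $U$.

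By Rolle's theorem, the subset of $I$ where $|E|\le Cb/Q$ is a union of $O(1)$ intervals. Let $I'$ be the longest, of length $\ell$. Lemma \ref{roots} gives $M_I\ll Z^{\eps/2}(1+\ell b^{-1/e})$. It therefore suffices to prove that
\begin{equation}\label{graph_goal}
\sum_I\ell b^{-1/e}\ll XQ^{-\xi}\log Z,
\end{equation}
where the sum is over those $I$ with $\ell b^{-1/e}\ge C_1$, for a large constant $C_1$.

If $|E|\ll M$ on a subinterval of length $l$, then $|E^{(j)}|\ll Ml^{-j}$ throughout that subinterval for $0\le j\le e+1$. Indeed, divided differences give this at some point for each $j$. For $j=e+1$ it then holds at every point, and we integrate downwards. Applying this to $I$ and $I'$ with $j=e+1$ gives
\[H\ll H_b,\qquad\ell\ll XZ^{-1/(e+1)}=Z^\rho,\qquad\text{where}\quad\rho=\xi-\frac1{e+1}.\]
Since $\ell\ge C_1$, we have $\rho>0$. Taking $j=e$ shows that the leading coefficient $A_e$ of $A$ satisfies
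\begin{equation}\label{leading}
|bG^{(e)}(x)-e!A_e|\ll H^{-e}\qquad(x\in I).
\end{equation}
Since $H\ge C_1$, it follows that $1\le|A_e|\ll bYX^{-e}$.

This has two consequences. First, $X^e\ll bY\ll Z$, so $\xi\le1/e+O(1/\log Z)$. Second, $C_1\le\ell b^{-1/e}\ll Y^{1/e}Z^{-1/(e+1)}$, so $Y\ge Z^{e/(e+1)}$. Thus
\begin{equation}\label{two_facts}
Q^{-1/e}\ll Q^{-\xi},\qquad Q^{e+1}\le Z.
\end{equation}

Now expand $E$ by Taylor's theorem at a point of $I'$. Together with \eqref{graph_norm}, this gives
\[1\ll\frac bQ\Bigl(\frac H\ell\Bigr)^e+\Bigl(\frac H{H_b}\Bigr)^{e+1}.\]
If the first term is the larger, then $\ell b^{-1/e}\ll HQ^{-1/e}\ll HQ^{-\xi}$. Since $\sum H\ll X$, these intervals are acceptable in \eqref{graph_goal}.

The remaining intervals have $H\asymp H_b$. Consider those with $B\le b<2B$, where $B\ll Q$ is a power of $2$. By disjointness, there are $O((BY)^{1/(e+1)})$ of them. On the other hand, the derivative of $bG^{(e)}$ has constant sign and size $\asymp H_b^{-e-1}$ on $U$. So, given $b$ and $A_e$, \eqref{leading} confines $I$ to an interval of length $O(H_b)$, which leaves $O(1)$ choices of $I$. Hence there are also $O(B^2YX^{-e})$ of them.

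Each of these intervals contributes $O(Z^\rho B^{-1/e})$ to \eqref{graph_goal}. Their total contribution is thus
\[\ll X\min\Bigl\{Q^{-\frac1{e+1}}B^{-\frac1{e(e+1)}},\ B^{2-\frac1e}Q^{-1}Z^{-e\rho}\Bigr\}.\]
If $B\ge Q^{e(e+1)\rho}$, the first term in the minimum is at most $Q^{-\xi}$. Otherwise $B\le Z^{e\rho}$ by \eqref{two_facts}, and the second term is at most $B^{1-1/e}Q^{-1}\ll Q^{-1/e}\ll Q^{-\xi}$. Summing over the $O(\log Z)$ values of $B$ proves \eqref{graph_goal}.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{congruence}(2)]
We return to the notation of Section \ref{decomposition_section}. By Lemma \ref{easy} and \eqref{packing}, the non-graphical intervals in $\cF$ contain $O(N^{\lambda_0+4\eps})$ solutions. For a graphical interval, the degree $e$ of $A$ satisfies $e+1\le n_W\le r$, so we may fix $e$.

If $\pm P=by-A(x)$, then $\|P\|_I=b\delta+\sup_I|bg-A|$, so \eqref{norm_one} gives \eqref{graph_norm} with $G=g$ and $Q=q$. By \eqref{close}, $|g^{(j)}|\asymp YN^{-j}$ on $I_0$ for $1\le j\le r$. Lemma \ref{graphs} with $X=N$, together with \eqref{packing}, shows that these intervals contain $O(N^{\lambda_0+3\eps})$ solutions.

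If $\pm P=bx-A(y)$, we exchange the coordinates. Let $G$ be the inverse of $g$, defined on $g(I_0)$. By \eqref{close}, the derivatives of $\phi^{-1}$ are those of $z^{1/c}$ up to $o(1)$, so $|G^{(j)}|\asymp NY^{-j}$ for $1\le j\le r$. All but $O(1)$ of the solutions with $n\in I$ have $m\in g(I)$, and these satisfy $|n-G(m)|\ll N/Z$.

To check \eqref{graph_norm}, put $\Phi'(u,w)=(x+wN/Z,\ g(x))$ with $x=x_0+|I|u$, where $x_0$ is the left endpoint of $I$. We have $g'\asymp Y/N$ near $I_0$, and $N/Z\le1\le|I|$. So the image of $[0,1]\times[-1,1]$ under either of $\Phi$, $\Phi'$ lies in the image of a bounded square under the other. Both $P\circ\Phi$ and $P\circ\Phi'$ have bounded degree, and so
\[bN/Z+\sup_{g(I)}|bG-A|=\sup_{[0,1]\times[-1,1]}|P\circ\Phi'|\asymp\|P\|_I\asymp1.\]
Lemma \ref{graphs} now applies to the intervals $g(I)$, with $(Y,N)$ in place of $(X,Y)$. Its bound is symmetric in these parameters, so we again get $O(N^{\lambda_0+3\eps})$ solutions.

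There are at most $N^\eps$ choices of $I_0$, which proves \eqref{goal}. The theorem follows on summing over dyadic ranges of $n$, since $\eps$ is arbitrary.
\end{proof}

\section{Proofs of Theorems \ref{main_powers} and \ref{main_poly}}
\begin{proof}[Proof of Theorem \ref{main_poly}]
We may assume that $\alpha_d\ne0$. Condition (1) of Proposition \ref{criterion} is Weyl's equidistribution theorem. Only finitely many $n$ have $\floor{f(n)}=0$, and for the other $n\le N$, the relation $p^k\mid\floor{f(n)}$ forces $p\ll N^{d/k}$. By Theorem \ref{congruence}(1), for small $\eps>0$ the number of these $n$ with some such $p>R$ is
\[\ll\sum_{R<p\ll N^{d/k}}p^{k\eps}\bigl(1+Np^{-k/d}\bigr)\ll N^{d/k+d\eps}+NR^{1+k\eps-k/d}.\]
Since $k>d$, this gives condition (2).
\end{proof}

For Theorem \ref{main_powers} we also need a standard estimate for small moduli.

\begin{lemma}\label{small_moduli}
Let $f$ have non-integer index $c>1$. There is $\eta_0>0$ such that for all positive integers $q,s\le N^{\eta_0}$,
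\[\#\{N<n\le2N: s\mid n,\ q\mid\floor{f(n)}\}=\frac N{qs}+O(N^{1-\eta_0}).\]
\begin{proof}
Put $j=\ceil{c}$. For $1\le h\le N^{\eta_0}$, the $j$th derivative of $x\mapsto hf(sx)/q$ on $[N/s,2N/s]$ has size $\asymp\omega=hs^jf(N)/(qN^j)$. If $\eta_0$ is small, then $N^{-1}\le\omega\le N^{-(j-c)/2}$. Van der Corput's estimate \cite[Theorem 5.13]{Ti} gives
\[\sum_{N/s<m\le2N/s}e^{2\pi ihf(sm)/q}\ll N\omega^{1/(2^j-2)}+N^{1-2^{2-j}}\omega^{-1/(2^j-2)},\]
which is $O(N^{1-2\eta_0})$ for small $\eta_0$. Now apply the Erd\H os--Tur\'an inequality to the interval $[0,1/q)$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main_powers}]
Let $N$ be large, and let $S_t$ count the $n\in(N,2N]$ with $t^k\mid\floor{f(n)}$. The number of $k$-free values in this range is $\sum_t\mu(t)S_t$, and $S_t=0$ unless $t\ll f(N)^{1/k}$. Put $\eta_1=\eta_0/(5k)$. By Lemma \ref{small_moduli},
\[\sum_{t\le N^{\eta_1}}\mu(t)S_t=\frac N{\zeta(k)}+O(N^{1-\eta_1}).\]
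By Theorem \ref{congruence}(2),
\begin{equation}\label{tail}
\sum_{t>N^{\eta_1}}S_t\ll N^{c/k+2\eps}+N^{1+\eps-\eta_1(k/c-1)}.
\end{equation}
As $c<k$, this saves a power of $N$ when $\eps$ is small. Summing over dyadic ranges proves the first assertion.

Now take $f(x)=x^c$. For each fixed $q$, the sequence $p^c/q$ is equidistributed (mod $1$) as $p$ runs over the primes; see for instance \cite{BKMST}. As in Proposition \ref{criterion}, it remains to bound the number of primes $p\in(N,2N]$ with $t^k\mid\floor{p^c}$ for some $t>R$. By \eqref{tail}, the range $t>N^{\eta_1}$ contributes $o(N/\log N)$. For each $t\le N^{\eta_1}$, we apply Selberg's upper bound sieve to the integers counted by $S_t$, sifting by the primes up to $N^{\eta_1}$. By Lemma \ref{small_moduli}, the number of primes among them is
\[\ll\frac{N}{t^k\log N}+N^{1-\eta_0+3\eta_1}.\]
The sum of this over $R<t\le N^{\eta_1}$ is $O(N/(R\log N))+o(N/\log N)$. Letting $N\to\infty$ and then $R\to\infty$ completes the proof.
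\end{proof}

\begin{thebibliography}{99}
\bibitem{BBBSW} R. C. Baker, W. D. Banks, J. Br\"udern, I. E. Shparlinski and A. J. Weingartner, \emph{Piatetski-Shapiro sequences}, Acta Arith. 157 (2013), 37--68.
\bibitem{BS} W. Banks and I. E. Shparlinski, \emph{On the greatest common divisor of integer parts of polynomials}, arXiv:2205.00253.
\bibitem{BKMST} V. Bergelson, G. Kolesnik, M. Madritsch, Y. Son and R. Tichy, \emph{Uniform distribution of prime powers and sets of recurrence and van der Corput sets in $\bZ^k$}, Israel J. Math. 201 (2014), 729--760.
\bibitem{BR} V. Bergelson and F. K. Richter, \emph{On the density of coprime tuples of the form $(n,\floor{f_1(n)},\dots,\floor{f_k(n)})$, where $f_1,\dots,f_k$ are functions from a Hardy field}, in Number Theory -- Diophantine Problems, Uniform Distribution and Applications, Springer, 2017, 109--135.
\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.
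\bibitem{BH} N. Brisebarre and G. Hanrot, \emph{Integer points close to a transcendental curve: an algorithmic approach}, arXiv:2606.04858.
\bibitem{CZ1} X. Cao and W. Zhai, \emph{The distribution of square-free numbers of the form $[n^c]$}, J. Th\'eor. Nombres Bordeaux 10 (1998), 287--299.
\bibitem{CZ2} X. Cao and W. Zhai, \emph{The distribution of square-free numbers of the form $[n^c]$, II}, Acta Math. Sinica (Chin. Ser.) 51 (2008), 1187--1194.
\bibitem{Ch} J. Champagne, \emph{On the greatest common divisor of $n,\floor{\alpha_1n},\floor{\alpha_2n^2},\dots,\floor{\alpha_kn^k}$}, arXiv:2607.27533.
\bibitem{Co} D. Coppersmith, \emph{Small solutions to polynomial equations, and low exponent RSA vulnerabilities}, J. Cryptology 10 (1997), 233--260.
\bibitem{De} J.-M. Deshouillers, \emph{A remark on cube-free numbers in Segal--Piatetski-Shapiro sequences}, Hardy-Ramanujan J. 41 (2018), 127--132.
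\bibitem{EV} J. Ellenberg and A. Venkatesh, \emph{On uniform bounds for rational points on nonrational curves}, Int. Math. Res. Not. (2005), 2163--2181.
\bibitem{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987), 225--240.
\bibitem{HB} D. R. Heath-Brown, \emph{Sums and differences of three $k$th powers}, J. Number Theory 129 (2009), 1579--1594.
\bibitem{Ho} P. Holdridge, \emph{On the probability that the integer parts of polynomials are coprime}, arXiv preprint, November 2026.
\bibitem{Hu} M. N. Huxley, \emph{The integer points in a plane curve}, Funct. Approx. Comment. Math. 37 (2007), 213--231.
\bibitem{HS} M. N. Huxley and P. Sargos, \emph{Points entiers au voisinage d'une courbe plane de classe $C^n$}, Acta Arith. 69 (1995), 359--366.
\bibitem{KS} S. V. Konyagin and T. Steger, \emph{On polynomial congruences}, Math. Notes 55 (1994), 596--600.
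\bibitem{Le} P. Letendre, \emph{The number of integer points close to a polynomial}, arXiv:1901.10004.
\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006), 591--616.
\bibitem{Ri} G. J. Rieger, \emph{Remark on a paper of Stux concerning squarefree numbers in non-linear sequences}, Pacific J. Math. 78 (1978), 241--242.
\bibitem{St} I. E. Stux, \emph{Distribution of squarefree integers in non-linear sequences}, Pacific J. Math. 59 (1975), 577--584.
\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford University Press, 1986.
\bibitem{VW} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. 174 (1995), 147--240.
\bibitem{Wa} M. N. Walsh, \emph{Bounded rational points on curves}, Int. Math. Res. Not. (2015), 5644--5658.
\bibitem{ZL} M. Zhang and J. Li, \emph{On the distribution of cube-free numbers with the form $[n^c]$}, arXiv:1702.00165.
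\end{thebibliography}

\end{document}
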